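# On the melting of a domain wall in the Landau–Lifshitz equation at large times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long time behaviour of solutions of the Landau–Lifshitz equation $S_t=(S_{xx}-4c^2S_3e_3)\times S$, $|S|=1$, with a domain wall initial datum

$$S(x,0)\to\pm e_3\quad\text{as } x\to\pm\infty .$$

The datum is smooth and approaches its limits exponentially. No smallness or genericity is assumed. We prove the following.

- In the isotropic case $c=0$ the wall spreads faster than diffusively. Its limiting profile is $S_3=x/\sqrt{x^2+\ell^2}$, where $\ell^2=\frac{4n}{\pi}\,t\log\frac{t}{\log t}$, and the transported magnetization is asymptotic to $\ell$. The datum enters only through the positive integer $n$.
- In the easy-plane case $c>0$ the wall spreads ballistically. In the cone $|x|<4ct$ the spins form a spiral of wave number $2c$ with $S_3=x/(4ct)$. To leading order, solitons and radiation only shift the phase of the spiral.

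Logarithmically enhanced diffusion and ballistic melting had been predicted from numerical and formal arguments. The proof folds the spectral curve by an involution and recovers the spin from the folded Riemann–Hilbert problem at the fixed points of the involution.

## 1 Introduction

This paper concerns the Cauchy problem for the Landau–Lifshitz (LL) equation

$$S_t=(S_{xx}-4c^2S_3e_3)\times S,\qquad S=(S_1,S_2,S_3)\in\mathbb S^2,\quad x\in\mathbb R,\ t\ge0, \tag{1.1}$$

where $e_3=(0,0,1)$ and $c\ge0$, with the step-like initial datum

$$S(x,0)=S_0(x)\to\pm e_3\quad\text{as }x\to\pm\infty. \tag{1.2}$$

The equation describes a classical ferromagnet, which is isotropic for $c=0$ and has an easy plane for $c>0$. It is integrable [FT]. We ask how the wall between the two oppositely magnetized domains melts, and how fast the transported magnetization

$$m(t)=\int_0^\infty\big(1-S_3(x,t)\big)\,dx$$

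grows.

The question comes from spin transport. Simulations of a domain wall in the isotropic quantum chain suggested a growth exponent close to $3/5$ [GKSS], and were later interpreted as diffusion with slowly decaying corrections [MMK]. Gamayun, Miao and Ilievski [GMI] studied the classical problem (1.1), (1.2). They computed the scattering data of a particular wall and reconstructed its evolution numerically. They found ballistic melting for $c>0$ and logarithmically enhanced diffusion for $c=0$, and they related the latter to a singularity of the scattering data at the origin. Misguich, Pavloff and Pasquier [MPP] found quantitative agreement between the quantum chain and the LL equation near the isotropic point, and constructed a variational approximation for $c=0$. For recent work on the classical chain see [Sa]. To our knowledge, neither melting law has been proved for any initial datum.

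The rigorous theory treats neighbouring situations. For easy-axis anisotropy the energy controls $\int(1-S_3^2)\,dx$, so a wall cannot melt. The asymptotic stability of static walls is studied in [IMS, LWZ]. For $c=0$, the self-similar solutions $S(x/\sqrt t)$ and their perturbations are well understood [GRV, BV]. However, their limits at $\pm\infty$ are never antipodal.

The obstruction is spectral. For $c=0$ the LL equation is gauge equivalent to the focusing nonlinear Schrödinger (NLS) equation [FT], and (1.2) forces a spectral singularity at the origin. Such singularities are excluded in the general long time analysis of [BJM]. The closest rigorous result is due to Kamvissis [K]. He showed that near the ray of a spectral singularity the NLS field has size $(\log t/t)^{1/2}$ and is described by a genus zero model. To find the spin and the magnetization, one needs in addition the Jost solutions and their derivative at the singular point itself.

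We use one hypothesis.

**Assumption 1.1.** The map $S_0:\mathbb R\to\mathbb S^2$ satisfies (1.2), $S_0'$ is a Schwartz function, and $|S_0'(x)|\le Ce^{-2\sigma|x|}$ for some $\sigma>0$.

By a *solution* we mean a smooth solution of (1.1) such that $S\mp e_3$ and all its derivatives decay faster than any power as $x\to\pm\infty$, locally uniformly in $t$.

**Theorem 1.2.** *Every datum satisfying Assumption 1.1 has a solution defined for all $t\ge0$.*

Let $a(k)$ be the inverse transmission coefficient of $S_0$, defined in Section 2.2. It is analytic in a neighbourhood of the closed upper half-plane and has finitely many zeros in that half-plane. The boundary conditions force $a(c)=0$. The other zeros may be real or multiple, and may have equal real parts.

**Theorem 1.3.** *Let $S$ be a solution whose datum satisfies Assumption 1.1. Then the following holds as $t\to\infty$.*

**(a) Isotropic case, $c=0$.** *Let $n\ge1$ be the order of the zero of $a$ at $k=0$, and put*

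$$\ell(t)=\Big(\frac{4n}{\pi}\,t\,\log\frac{t}{\log t}\Big)^{1/2}. \tag{1.3}$$

*For every $\xi_0>0$, uniformly for $t^{1/4}\le|x|\le\xi_0\ell(t)$,*

$$S_3(x,t)=\frac{x}{\sqrt{x^2+\ell(t)^2}}+O\Big(\frac1{\log t}\Big). \tag{1.4}$$

*The restriction $|x|\ge t^{1/4}$ can be dropped if $a$ has no zeros on $i(0,\infty)$. In all cases $S_3(\ell\xi,t)-\xi/\sqrt{1+\xi^2}\to0$ in $L^1(\mathbb R,d\xi)$, and*

$$m(t)^2=\frac{4n}{\pi}\,t\,\big(\log t-\log\log t+O(1)\big). \tag{1.5}$$

*Moreover, $n=1$ if and only if $\int_{\mathbb R}(S_1+iS_2)(x,0)\,dx\neq0$.*

**(b) Easy-plane case, $c>0$.** *Let $\mathcal V$ be the finite set $\{\pm4c\}\cup\{-4\operatorname{Re}k:\ a(k)=0,\ \operatorname{Im}k\ge0\}$. Fix $\xi\notin\mathcal V$ and let $x=\xi t$. If $|\xi|>4c$, then $S_3=\operatorname{sgn}\xi+O(t^{-1}\log t)$. If $|\xi|<4c$, then*

$$S_3=\frac{\xi}{4c}+O\Big(\frac{\log t}{t}\Big),\qquad S_1+iS_2=\sqrt{1-\frac{\xi^2}{16c^2}}\;e^{-2icx+i\vartheta(\xi)}+O\Big(\frac{\log t}{t}\Big), \tag{1.6}$$

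*with the phase $\vartheta$ given by (5.7). The convergence of $S_3(\xi t,t)$ also holds in $L^1(\mathbb R,d\xi)$, and $m(t)=2ct+o(t)$. If $0\notin\mathcal V$, then for some constant $m_0$*

$$m(t)=2ct-\frac{\log|a(0)|}{2\pi c}\,\log t+m_0+o(1). \tag{1.7}$$

**Remark 1.4.** The local exponent $d\log\ell/d\log t$ is close to $0.6$ when $t$ is a few hundred, which is the value seen in [GKSS]. We make no claim about the quantum chain. For $c=0$, $S$ is also the tangent of a vortex filament moving by the binormal flow, and (1.2) describes a hairpin. The axial displacement of the point $x=0$ of the hairpin is $m(t)-m(0)$.

The method follows the analysis by Grava and Minakov [GM] of the modified Korteweg–de Vries equation with step-like data. They fold a symmetric Riemann–Hilbert (RH) problem by a square root change of the spectral variable, and recover the field using the folded solution at a branch point of the fold. They also collect the effect of solitons and radiation in one scalar function.

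Here the same operation takes the curve $\lambda^2=k^2-c^2$ to the $k$-plane. The resulting gauge relation with an NLS-type system is classical [NS]. What we exploit is that a domain wall forces zeros of the scattering data at the two branch points $k=\pm c$, where the spin is read off. For $c>0$ these zeros give the local exponent at the stationary point an imaginary part $-1/2$, which produces the linear profile. For $c=0$ they merge, and we use a $g$-function with large parameter $\log t$, in the spirit of [DVZ, K]. In both cases the scalar function has its cut on the vertical line through the stationary point, so the remaining real zeros of $a$ need no treatment.

**Example 1.5.** Take $S_3=\tanh x$ and $S_1+iS_2=e^{i\beta\tanh x}\operatorname{sech}x$ at $t=0$, with $c=0$. Then $\int(S_1+iS_2)\,dx=\pi J_0(\beta)$, where $J_0$ is the Bessel function. Hence $m(t)\sim2\sqrt{t\log t/\pi}$ whenever $J_0(\beta)\ne0$, in particular for the untwisted wall $\beta=0$. At the zeros of $J_0$ the constant is larger by a factor of at least $\sqrt2$.

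The plan is as follows. Section 2 contains the scattering theory and the RH problem, and Section 3 the model problems. Parts (a) and (b) of Theorem 1.3 are proved in Sections 4 and 5. Theorem 1.2 is proved in the Appendix.

## 2 Preliminaries

We write $\sigma_j$ for the Pauli matrices, $\Phi_j$ for the columns of a matrix $\Phi$, and $f^*(k)=\overline{f(\bar k)}$. We put

$$\mathsf S=S\cdot\boldsymbol\sigma,\qquad w=S_1+iS_2,\qquad h(x,t)=\int_x^\infty(1-S_3)\,dy .$$

Since $\partial_tS_3=-\partial_x(S\times S_x)_3$,

$$m(t)-\int_{-\infty}^0(1+S_3)\,dx\quad\text{is constant in time.} \tag{2.1}$$

### 2.1 Lax pair and folding

For $v\in\mathbb C^3$ let

$$L[v]=\begin{pmatrix}kv_3&(k-c)(v_1-iv_2)\\(k+c)(v_1+iv_2)&-kv_3\end{pmatrix}.$$

With $j=S\times S_x$, consider the system

$$F_x=UF,\quad F_t=VF,\qquad U=-iL[S],\quad V=iL[j]-2ikL[S]+2ic^2S_3\sigma_3. \tag{2.2}$$

This is the folded form of the usual Lax pair [FT]. Indeed, let $\lambda^2=k^2-c^2$, $\Lambda=\operatorname{diag}(\lambda,\lambda,k)$ and $\Lambda'=\operatorname{diag}(k\lambda,k\lambda,\lambda^2)$. Identify $v$ with $-iv\cdot\boldsymbol\sigma$, so that the commutator becomes twice the cross product. The usual pair is $(\Lambda S,\,-\Lambda j+2\Lambda'S)$. Conjugation by $\big(\frac{k-c}{k+c}\big)^{\sigma_3/4}$ turns it into (2.2), which no longer contains $\lambda$.

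We have $\Lambda u\times\Lambda v=\Lambda'(u\times v)$ and $\Lambda S\times\Lambda'S=-c^2S_3\Lambda(S\times e_3)$. Hence, for an arbitrary vector field $j$, the compatibility condition of (2.2) is

$$\Lambda\,(S_t+j_x-4c^2S_3\,S\times e_3)-2\Lambda'(S_x+S\times j)=0. \tag{2.3}$$

For $j=S\times S_x$ this is (1.1).

Define $G(x,t)\in SU(2)$ by $G_x=\frac12\mathsf S_x\mathsf SG$ and $G(+\infty,t)=I$. Then $\mathsf S=G\sigma_3G^{-1}$. Since $U=-ik\mathsf S+c(S\times e_3)\cdot\boldsymbol\sigma$, the matrix $\Phi=G^{-1}F$ satisfies

$$\Phi_x=(-ik\sigma_3+Q)\Phi,\qquad Q=G^{-1}\big(c(S\times e_3)\cdot\boldsymbol\sigma-\tfrac12\mathsf S_x\mathsf S\big)G. \tag{2.4}$$

Both terms in the bracket anticommute with $\mathsf S$, so $Q$ is off-diagonal. It is a Schwartz function of $x$, and $Q(x,0)=O(e^{-2\sigma|x|})$.

### 2.2 Jost solutions and direct scattering

Put

$$\theta=kx+2(k^2-c^2)t,\qquad k_0=-\frac{x}{4t},\qquad\text{so that}\quad\theta(k)=\theta(k_0)+2t(k-k_0)^2 .$$

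The matrix $G_-=G(-\infty,0)$ is off-diagonal. For real $k$ let $F^\pm$ be the solutions of $F_x=UF$ such that $F^+e^{i\theta\sigma_3}\to I$ as $x\to+\infty$ and $F^-e^{i\theta\sigma_3}\to G_-$ as $x\to-\infty$. They also satisfy $F_t=VF$, because $(\partial_t-V)F^\pm$ solves the $x$-equation and tends to zero at $\pm\infty$. Therefore $\Phi^\pm=G^{-1}F^\pm$ are related by

$$\Phi^-=\Phi^+T(k),\qquad\det T=1,$$

with $T$ independent of $x$ and $t$.

As $x\to-\infty$, $\Phi^-e^{i\theta\sigma_3}$ tends to the diagonal matrix $G(-\infty,t)^{-1}G_-$. By (2.4) this is also the limit of $T(k)$ as $k\to\infty$. It is thus independent of $t$ and equals $I$. So $\Phi^\pm$ are the Jost solutions of (2.4) with the standard normalization.

**Lemma 2.1.**

1. *The matrix $(\Phi_1^-,\Phi_2^+)e^{i\theta\sigma_3}$ is analytic for $\operatorname{Im}k>0$, and $(\Phi_1^+,\Phi_2^-)e^{i\theta\sigma_3}$ is analytic for $\operatorname{Im}k<0$. Both are $I+O(k^{-1})$ in the closed half-planes.*
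2. *There is a matrix $\mathcal U(x,t;k)$, entire in $k$, with $\Phi^\pm(x,t;k)=\mathcal U(x,t;k)\Phi^\pm(0,0;k)$. The matrices $\Phi^\pm$ and $T$ are analytic for $|\operatorname{Im}k|<\sigma$, and $T\to I$ at infinity in every smaller strip.*
3. *The matrix $T$ has the form*
$$T=\begin{pmatrix}a&-b^*\\b&\tilde a\end{pmatrix},\qquad \tilde a=\frac{k+c}{k-c}\,a^*,\qquad a\tilde a+bb^*=1. \tag{2.5}$$
4. *The function $a=\det(\Phi_1^-,\Phi_2^+)$ has finitely many zeros in $\operatorname{Im}k\ge0$, and $a(c)=\tilde a(-c)=0$.*

*Proof.* Property 1 is the standard consequence of the Volterra equations for (2.4) with a Schwartz potential [AKNS]. At $t=0$ the same equations, with the exponential decay of $Q$, give the assertions about the strip. The solution of (2.2) equal to $I$ at $(0,0)$ is entire in $k$. This gives $\mathcal U$ and extends the analyticity to all $(x,t)$.

For property 3 let $H=\operatorname{diag}(k+c,k-c)$ and $H'=\operatorname{diag}(k-c,k+c)$, with $k$ real. The matrix $HU$ is anti-Hermitian, so $F^\dagger HF$ does not depend on $x$. Hence

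$$(F^+)^\dagger HF^+=H,\qquad (F^-)^\dagger HF^-=H',\qquad T^\dagger HT=H'. \tag{2.6}$$

The first row of $H'T^{-1}=T^\dagger H$ gives (2.5).

The zeros of $a$ are finite in number by properties 1 and 2. At $k=c$ the matrix $U$ preserves the line $\mathbb Ce_2$. By their normalizations, both $F_2^+$ and $F_1^-$ lie on this line, so $a(c)=0$. Similarly $F_1^+$ and $F_2^-$ lie on $\mathbb Ce_1$ at $k=-c$, so $\tilde a(-c)=0$. ∎

The next lemma recovers the spin at the branch points of the fold.

**Lemma 2.2.** *We have*

$$\big(\Phi_1^+(-c),\Phi_2^+(c)\big)=e^{ic(x+h)}G^{-1},\qquad \Phi_1^+(-c)=-b(-c)\Phi_2^-(-c),\qquad|b(-c)|=1. \tag{2.7}$$

*Consequently*

$$\frac{1+S_3}2=|\Phi_{22}^+(c)|^2,\qquad\frac{1-S_3}2=|\Phi_{22}^-(-c)|^2,\qquad w=2b(-c)\,\overline{\Phi_{22}^+(c)}\,\Phi_{22}^-(-c). \tag{2.8}$$

*If $c=0$, then*

$$\frac{1+S_3}2=\Phi_{11}^+(0)\Phi_{22}^+(0),\qquad x+h=i\big[(\Phi^+)^{-1}\partial_k\Phi^+\big]_{11}\Big|_{k=0},\qquad|a'(0)|=\Big|\int_{\mathbb R}w\,dx\Big|. \tag{2.9}$$

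*Proof.* Solving the $x$-equation on the invariant lines gives $F_1^+(-c)=e^{ic(x+h)}e_1$ and $F_2^+(c)=e^{ic(x+h)}e_2$. This is the first identity in (2.7). The other two follow from $\Phi_1^+=\tilde a\Phi_1^--b\Phi_2^-$, (2.5) and $\tilde a(-c)=0$.

For $K=G^{-1}\in SU(2)$ we have $\mathsf S=K^\dagger\sigma_3K$. Thus $1+S_3=2|K_{22}|^2=2K_{11}K_{22}$, $1-S_3=2|K_{21}|^2$ and $w=-2\overline{K_{22}}K_{21}$. This proves (2.8) and the first formula in (2.9).

For $c=0$ the Volterra equations for $F^\pm$ give

$$F^+=I-ik\Big(x\sigma_3+\int_x^\infty(\sigma_3-\mathsf S)\,dy\Big)+O(k^2),$$

$$F^-G_-^{-1}=I-ik\Big(-x\sigma_3+\int_{-\infty}^x(\sigma_3+\mathsf S)\,dy\Big)+O(k^2).$$

The first expansion gives the formula for $x+h$. Together they give $T(0)=G_-$ and $a'(0)=-ib(0)\int\bar w\,dx$. ∎

### 2.3 Riemann–Hilbert problem

Fix $\sigma_0\in(0,\sigma)$ such that $a$ has no zeros in $0<\operatorname{Im}k\le2\sigma_0$. For a parameter $A\ge0$, divide the line $\operatorname{Re}k=k_0$ into

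$$\mathcal I=[k_0-iA,\,k_0+iA],\qquad\Gamma=\{k_0+iy:\ |y|\ge A\}.$$

The line is oriented downwards. Subscripts $+$ and $-$ denote limits from $\operatorname{Re}k>k_0$ and $\operatorname{Re}k<k_0$. Put $\alpha=a$ on the upper ray of $\Gamma$ and $\alpha=1/\tilde a$ on the lower ray. In our applications $\alpha$ is finite and nonzero. On each ray, $\log\alpha$ denotes the continuous branch that vanishes at infinity.

In the $j$-th quadrant with vertex $k_0$ we draw a curve $L_j$. It starts at the nearest endpoint of $\mathcal I$, runs diagonally to $|\operatorname{Im}k|=\sigma_0$, and then runs horizontally to infinity. Let $\Omega_+$ be the region to the right of $\mathcal I$ between $L_1$ and $L_4$. Let $\Omega_-$ be the region to the left of $\mathcal I$ between $L_2$ and $L_3$. Let $\Omega_j$ be the remainder of the $j$-th quadrant. Define $Z=\Phi^\pm$ in $\Omega_\pm$, and

$$
\begin{aligned}
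Z&=\Big(\frac{\Phi_1^-}{a},\Phi_2^+\Big)=\Phi^+\begin{pmatrix}1&0\\b/a&1\end{pmatrix}&&\text{in }\Omega_1,\\
Z&=\Big(\Phi_1^-,\frac{\Phi_2^+}{a}\Big)=\Phi^-\begin{pmatrix}1&b^*/a\\0&1\end{pmatrix}&&\text{in }\Omega_2,\\
Z&=\Big(\frac{\Phi_1^+}{\tilde a},\Phi_2^-\Big)=\Phi^-\begin{pmatrix}1&0\\-b/\tilde a&1\end{pmatrix}&&\text{in }\Omega_3,\\
Z&=\Big(\Phi_1^+,\frac{\Phi_2^-}{\tilde a}\Big)=\Phi^+\begin{pmatrix}1&-b^*/\tilde a\\0&1\end{pmatrix}&&\text{in }\Omega_4.
\end{aligned} \tag{2.10}
$$

In each line the first expression is the definition. The second is valid in the strip and exhibits the jump across $L_j$.

As in [GM], we replace poles by jumps on circles. Near a zero $k_j$ of $a$ with $\operatorname{Im}k_j>0$, we can write $\Phi_1^-=p\,\Phi_2^++av$, where the scalar $p$ and the vector $v$ are analytic and $p(k_j)\ne0$. By Lemma 2.1(2), $p$ can be chosen independent of $(x,t)$. In a small disc around $k_j$ we multiply $Z$ on the right by

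$$\begin{pmatrix}1&0\\-p/a&1\end{pmatrix}\quad\text{if }k_j\in\Omega_1,\qquad\begin{pmatrix}1&-1/(pa)\\0&1\end{pmatrix}\quad\text{if }k_j\in\Omega_2 .$$

This removes the pole, whatever its order. The zeros of $\tilde a$ in the lower half-plane are treated in the same way. The resulting matrix solves the following problem.

**Riemann–Hilbert problem 1.**

1. $Z$ is piecewise analytic and locally bounded, and $\det Z=1$.
2. On the curves $L_j$ it has the jumps (2.10). On each circle the jump has the same triangular form as on the curve $L_j$ in that quadrant, with $b$ or $b^*$ replaced by an analytic function independent of $(x,t)$.
3. $Z_-=Z_+T$ on $\mathcal I$, and $Z_-=Z_+\alpha^{\sigma_3}$ on $\Gamma$.
4. $Ze^{i\theta\sigma_3}\to I$ as $k\to\infty$.

In $\Omega_\pm$, property 4 follows from (2.10) and Lemma 2.1. Here we use that $|e^{2i\theta}|\le1$ in the first and third quadrants and $|e^{-2i\theta}|\le1$ in the other two. Real zeros of $a$ produce no singularities of $Z$.

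## 3 Model problems

We collect three classical model solutions and the small norm estimate.

### 3.1 The problem on a segment

Let $\mathsf J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$. For $\zeta\notin[-i,i]$ put

$$P(\zeta)=\begin{pmatrix}\cos\chi&\sin\chi\\-\sin\chi&\cos\chi\end{pmatrix},\qquad\chi=\frac i4\log\frac{\zeta-i}{\zeta+i},\qquad\chi(\infty)=0. \tag{3.1}$$

On the segment $\chi_-=\chi_+-\pi/2$, so $P_-=P_+\mathsf J$. The matrix $P$ tends to $I$ at infinity and has fourth root singularities at $\pm i$. For $\zeta>0$ we have $\cos2\chi=\zeta/\sqrt{1+\zeta^2}$.

### 3.2 The Airy problem

Number the sectors $\arg\tau\in(0,\frac{2\pi}3)$, $(\frac{2\pi}3,\pi)$, $(-\pi,-\frac{2\pi}3)$, $(-\frac{2\pi}3,0)$ by I, II, III, IV. There is a unimodular matrix $\Psi_{\rm Ai}(\tau)$, equal to an entire function in each sector, with the following properties [DKMVZ]. Its jumps are

$$\Psi_{\rm I}=\Psi_{\rm IV}\begin{pmatrix}1&1\\0&1\end{pmatrix}=\Psi_{\rm II}\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad\Psi_{\rm III}=\Psi_{\rm II}\,\mathsf J=\Psi_{\rm IV}\begin{pmatrix}1&0\\1&1\end{pmatrix}. \tag{3.2}$$

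Uniformly as $\tau\to\infty$,

$$\Psi_{\rm Ai}(\tau)\,e^{\frac23\tau^{3/2}\sigma_3}=\tau^{-\sigma_3/4}M_0\big(I+O(\tau^{-3/2})\big),\qquad M_0=\frac1{\sqrt2}\begin{pmatrix}1&i\\i&1\end{pmatrix}. \tag{3.3}$$

### 3.3 The parabolic cylinder problem

Let $r_1,r_2,\nu\in\mathbb C$ satisfy $r_1r_2\ne0$ and $1+r_1r_2=e^{2\pi\nu}$. Put $\mathsf e(\eta)=\eta^{2i\nu}e^{2i\eta^2}$, with the principal branch. There is a unimodular matrix $\Psi_{\rm PC}(\eta)$, analytic off the four diagonal rays, with the following properties ([I]; see [GM, Section 6.1.1] for this normalization).

On the rays in quadrants $1,2,3,4$, its value from the upper or lower sector equals its value from the right or left sector multiplied, respectively, by

$$\begin{pmatrix}1&0\\r_1\mathsf e&1\end{pmatrix},\quad\begin{pmatrix}1&r_2e^{-2\pi\nu}/\mathsf e\\0&1\end{pmatrix},\quad\begin{pmatrix}1&0\\-r_1e^{-2\pi\nu}\mathsf e&1\end{pmatrix},\quad\begin{pmatrix}1&-r_2/\mathsf e\\0&1\end{pmatrix}. \tag{3.4}$$

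The product $\Psi_{\rm PC}\,\eta^{-i\nu\sigma_3}$ is bounded near $0$, and at infinity

$$\Psi_{\rm PC}=I+\frac1\eta\begin{pmatrix}0&\gamma_1\\\gamma_2&0\end{pmatrix}+O(\eta^{-2}),\qquad\gamma_1\gamma_2=-\frac\nu4. \tag{3.5}$$

The construction uses only the connection formulas and the asymptotics of parabolic cylinder functions, which hold for complex order. Non-real $\nu$ also occurs for the nonlocal NLS equation [RS]. If $r_1=r_2=\nu=0$, we set $\Psi_{\rm PC}=I$.

### 3.4 Small norm problems

Let $\Sigma$ be a contour on which the Cauchy operator is bounded in $L^2$. Let $E$ be bounded and analytic off $\Sigma$, with $E(\infty)=I$. Suppose that its value on the left of $\Sigma$ is its value on the right times $J_E$, where $J_E-I\in L^1\cap L^\infty$. If $\|J_E-I\|_\infty$ is small enough, then [DZ, DKMVZ]

$$E(k)=I+\frac1{2\pi i}\int_\Sigma\frac{J_E(s)-I}{s-k}\,ds+O\Big(\frac{\|J_E-I\|_{L^2}^2}{\operatorname{dist}(k,\Sigma)}\Big). \tag{3.6}$$

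Our contours consist of a bounded number of segments, rays, circular arcs and fixed analytic arcs, so the constants are uniform.

## 4 Large time asymptotics: proof of Theorem 1.3, part (a)

Here $c=0$, $\tilde a=a^*$ and $|b(0)|=1$. A rotation of $S$ about $e_3$ conjugates $T$ by a diagonal unitary matrix, so we may assume $b(0)=1$. We decrease $\sigma_0$ so that $0$ is the only zero of $a$ in $|k|\le4\sigma_0$. Put

$$N=\frac n2\log\frac t{\log t},\qquad A=\sqrt{\frac N{2\pi t}},\qquad\zeta=\frac{k-k_0}A .$$

Then

$$\ell=4tA,\qquad A^n\asymp e^{-N}, \tag{4.1}$$

and the point $k=0$ corresponds to $\zeta=x/\ell$.

We first take $t^{1/4}\le x\le\xi_0\ell$. Then $\frac14t^{-3/4}\le-k_0\le\xi_0A$, and for large $t$ no zero of $a$ lies on $\Gamma$. The circles around purely imaginary zeros are given radius $1/t$ in the $k$-plane, and the other circles have a fixed radius. We keep the names of the contours in the $\zeta$-plane, where $\mathcal I=[-i,i]$. The constants $C,\delta>0$ below depend only on $S_0$ and $\xi_0$.

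### 4.1 The $g$-function

Let $R(\zeta)=\sqrt{\zeta^2+1}$ be analytic off $\mathcal I$, with $R\sim\zeta$ at infinity. Define

$$g(\zeta)=\frac2\pi\int_0^\zeta R(s)\,ds=\frac{\zeta R+\log(\zeta+R)}\pi\quad\text{for }\operatorname{Re}\zeta>0,\qquad g(-\zeta)=g(\zeta).$$

**Lemma 4.1.** *On $\mathcal I$ we have $g_++g_-=0$ and $|\operatorname{Im}g_+|\le\frac12$, with equality only at $\pm i$. On the rays $\pm i[1,\infty)$ we have $g_+-g_-=\pm i$. For $|\operatorname{Im}\zeta|\ge1$,*

$$\pm\operatorname{Im}g\ge\frac12+\frac2\pi|\operatorname{Re}\zeta|\,(|\operatorname{Im}\zeta|-1), \tag{4.2}$$

*with the upper sign in quadrants 1 and 3 and the lower sign in quadrants 2 and 4.*

*Proof.* For $|y|\le1$ we have $g_+(iy)=\frac{2i}\pi\int_0^y\sqrt{1-u^2}\,du$. For $y\ge1$ we have $\operatorname{Im}g_+(iy)=\frac12$. Also $g_-(iy)=\overline{g_+(iy)}$. This gives the first two assertions.

In the first quadrant $\operatorname{Im}R\ge0$ and $\operatorname{Re}R\ge\operatorname{Re}\zeta$. Integrating $g'=2R/\pi$ from $i$, first horizontally and then vertically, gives (4.2). The other quadrants follow by symmetry. ∎

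Let $\mathcal D_\pm$ be discs of a small fixed radius around $\pm i$. Inside them we deform the $L_j$ into the arcs on which $\operatorname{Re}g=0$. At $i$ these arcs leave at the angles $\pi/6$ and $5\pi/6$.

### 4.2 The scalar function

Define $\varphi$ by

$$i\varphi(\zeta)=\frac{iN}\pi\,\zeta R(\zeta)+\frac{R(\zeta)}{2\pi i}\int_\Gamma\frac{\log\alpha(k_0+As)}{R(s)(s-\zeta)}\,ds. \tag{4.3}$$

Then $e^{i(\varphi_+-\varphi_-)}=\alpha$ on $\Gamma$, $\varphi_++\varphi_-=0$ on $\mathcal I$, and $\varphi^*=\varphi$. Since $N\zeta^2/\pi=\theta-\theta(k_0)$ and $\log\alpha=O(k^{-1})$, the function $e^{i(\varphi-\theta)}$ has a nonzero limit $C_\infty(x,t)$ as $k\to\infty$.

The function $g/R-\zeta/\pi$ is analytic off $\Gamma$ and vanishes at infinity. Its jump is $\pm i/R$, and it has at most inverse square root singularities at $\pm i$. It is therefore the Cauchy integral of its jump. Hence

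$$e^{i\varphi}=e^{iNg}D,\qquad\log D(\zeta)=\frac{R(\zeta)}{2\pi i}\int_\Gamma\frac{\omega(s)\,ds}{R(s)(s-\zeta)}, \tag{4.4}$$

where $\omega=\log\alpha+N$ on the upper ray and $\omega=\log\alpha-N$ on the lower ray. In particular $D_+=e^\omega D_-$ on $\Gamma$ and $D_+D_-=1$ on $\mathcal I$.

**Lemma 4.2.** *The function $\log D$ is uniformly bounded on bounded sets. The same holds for its analytic continuations across $\mathcal I$ to $|\zeta|\le\frac12$. On the curves $L_j$ and on the circles, $|\log D|\le C\log^2(2+|\zeta|)$.*

*Proof.* In a fixed half-strip around the positive imaginary axis,

$$\log a(k)=n\log\frac k{k+i}+\sum_j\log\frac{k-k_j}{k+i}+O(1),$$

where the $k_j$ are the zeros on $i(0,\infty)$, counted with multiplicity. Along the upper ray of $\Gamma$ the imaginary parts of these logarithms are bounded, and $|k|\asymp A|s|$.

If $A|s|\le\sigma_0$, then (4.1) gives $\omega=n\log|s|+O(1)$. Otherwise $\log|s|\ge\frac13\log t$, while $|\omega|\le C\log t$ because $|k-k_j|\ge|k_0|$. By symmetry, on both rays

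$$|\omega(s)|\le C(1+\log|s|). \tag{4.5}$$

Moreover, $\omega$ is analytic and uniformly bounded in a fixed neighbourhood of each bounded part of $\Gamma$. On bounded sets the integral in (4.4) is therefore $O(1/|R(\zeta)|)$. This proves the first two assertions.

On the distant parts of the $L_j$, and on the circles of fixed radius, we have $|s-\zeta|\ge\delta(|s|+|\zeta|)$ for $s\in\Gamma$. There (4.5) gives the stated bound. On a circle of radius $1/t$ we have $|\zeta|\asymp A^{-1}$ and $\operatorname{dist}(\zeta,\Gamma)\ge\delta t^{-3/4}|\zeta|$. The part of $\Gamma$ with $|s-\zeta|\le|\zeta|/2$ then contributes $O(\log^2t)$, which is also $O(\log^2|\zeta|)$. ∎

### 4.3 Estimates of the jumps

Put $Y=Ze^{i\varphi\sigma_3}$. This matrix has no jump on $\Gamma$ and tends to $C_\infty^{\sigma_3}$ at infinity. In the triangular jumps of $Z$, the lower entries are multiplied by $e^{2i\varphi}$ and the upper entries by $e^{-2i\varphi}$.

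On $L_1\cup L_2$ we have $|a|\ge\delta A^n$, and on $L_3\cup L_4$ the same holds for $\tilde a$. By (4.1), (4.2) and Lemma 4.2, the off-diagonal entry of the jump on $L_j$ is at most

$$C\exp\Big(C\log^2(2+|\zeta|)-\frac{4N}\pi|\operatorname{Re}\zeta|(|\operatorname{Im}\zeta|-1)\Big).$$

It is thus bounded inside $\mathcal D_\pm$, and is $O(e^{-\delta N|\zeta|})$ outside.

In the variable $k$, the negative term in the exponent equals $-8t|\operatorname{Re}k-k_0|(|\operatorname{Im}k|-A)$. On every circle this is at most $-\delta t^{1/4}$, while the other factors are $O(e^{C\log^2t})$. So the jumps on the circles are $I+O(e^{-\delta t^{1/4}})$.

On $\mathcal I$,

$$Y_-=Y_+\begin{pmatrix}ae^{-2i\varphi_+}&-b^*\\b&\tilde ae^{2i\varphi_+}\end{pmatrix}. \tag{4.6}$$

For bounded $\zeta$ we have $a,\tilde a=O(e^{-N})$ and $b,b^*=1+O(e^{-N/n})$. By Lemma 4.1, the jump in (4.6) is bounded, and it equals $\mathsf J+O(e^{-\delta N})$ outside $\mathcal D_\pm$.

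The last estimate also holds for the analytic continuation of the jump to $|\zeta|\le\frac14$, because $|g|<\frac14$ there. We may therefore replace the part of $\mathcal I$ in this disc by the left semicircle, continuing $Y$, $P$ and $\varphi$ from the right. The interval $[0,\xi_0]$ then stays at a fixed distance from the contour.

### 4.4 Local parametrices

In $\mathcal D_+$ define $\tau$ by

$$\tfrac23\tau^{3/2}=\tfrac N2\pm iNg\qquad\text{for }\pm\operatorname{Re}\zeta>0 .$$

Then $N^{-2/3}\tau$ is a conformal coordinate independent of $t$. It maps $\mathcal I$, $L_1$, $\Gamma$, $L_2$ to the rays $\arg\tau=0,\frac{2\pi}3,\pi,-\frac{2\pi}3$.

Put $\rho=ie^{-\omega/2}$ and $\mu=\rho e^{N/2}$. Then $\rho^{\pm1}$ are analytic and uniformly bounded in $\mathcal D_+$, and $\mu^2=-1/a$. Let

$$W=(\rho D)^{\sigma_3}\quad\text{for }\operatorname{Re}\zeta>0,\qquad W=\mathsf J\,(D/\rho)^{\sigma_3}\quad\text{for }\operatorname{Re}\zeta<0 .$$

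The jump relations of $D$ give $W_-=W_+\mathsf J$ on $\mathcal I$ and $W_+=\mathsf JW_-$ on $\Gamma$. Hence $\tau^{-\sigma_3/4}M_0W$ has the same jump as $P$ on $\mathcal I$, and no jump on $\Gamma$. It follows that

$$B=PW^{-1}M_0^{-1}\tau^{\sigma_3/4}$$

has no jumps. Its singularity at $i$ is at most of inverse square root type, so $B$ is analytic in $\mathcal D_+$. Define

$$P_{\rm loc}=B\,\Psi_{\rm Ai}(\tau)\,e^{\frac23\tau^{3/2}\sigma_3}\,W .$$

The matrix $P_{\rm loc}e^{-i\varphi\sigma_3}$ equals $B\Psi_{\rm Ai}\mu^{\sigma_3}$ in the right half of the disc and $B\Psi_{\rm Ai}\mu^{\sigma_3}\mathsf J$ in the left half. By (3.2), its jumps on $L_1$, $L_2$ and $\mathcal I$, written as in RH problem 1, are

$$\begin{pmatrix}1&0\\1/a&1\end{pmatrix},\qquad\begin{pmatrix}1&1/a\\0&1\end{pmatrix},\qquad\begin{pmatrix}a&-1\\1&0\end{pmatrix}.$$

These are the jumps of $Z$ with $(b,b^*,\tilde a)$ replaced by $(1,1,0)$. By Section 4.3, and since $\operatorname{Im}g_+>0$ on $\mathcal I\cap\mathcal D_+$, the jumps of $Y$ and $P_{\rm loc}$ differ by $O(e^{-\delta N})$ in $\mathcal D_+$.

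By (3.3) and Lemma 4.2, $P_{\rm loc}^{\pm1}=O(N^{1/3})$ in the disc, and

$$P_{\rm loc}P^{-1}=I+O(N^{-1})\quad\text{on }\partial\mathcal D_+ .$$

In $\mathcal D_-$ we use $\sigma_2\overline{P_{\rm loc}(\bar\zeta)}\sigma_2$. The same estimates hold there, because $P$ and the jumps on $\mathcal I$ and $L_j$ have this symmetry.

### 4.5 The error and the end of the proof

Let $E=C_\infty^{-\sigma_3}YP^{-1}$ outside $\mathcal D_\pm$, and $E=C_\infty^{-\sigma_3}YP_{\rm loc}^{-1}$ inside. We have shown that $J_E-I=O(N^{-1})$ in $L^1\cap L^\infty$. By (3.6), in a fixed complex neighbourhood of $[0,\xi_0]$,

$$\Phi^+=C_\infty^{\sigma_3}\,E\,P\,e^{-i\varphi\sigma_3},\qquad E=I+O(N^{-1}). \tag{4.7}$$

We evaluate at $\zeta=x/\ell$. The diagonal factors cancel in the first formula of (2.9), so

$$\frac{1+S_3}2=\cos^2\chi(x/\ell)+O(N^{-1}).$$

This is (1.4) for $x>0$.

By Cauchy's estimate, the $\zeta$-derivatives of $EP$ and $\log D$ are bounded on $[0,\xi_0]$. The second formula of (2.9) then gives

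$$x+h(x,t)=\frac NA\,g'(x/\ell)+O(A^{-1})=\sqrt{x^2+\ell^2}+O(\ell/N).$$

Take $x=t^{1/4}$ and use $|h(0,t)-h(x,t)|\le2x$. We obtain $m(t)=\ell\,(1+O(1/\log t))$, which is (1.5).

The lower bound on $x$ was used only in connection with purely imaginary zeros. If there are none, the proof applies for all $0\le x\le\xi_0\ell$.

For $x<0$ we apply these results to the solution $(S_1,-S_2,-S_3)(-x,t)$. By (2.1) and (1.5), it has the same integer $n$.

On each half-line, the nonnegative functions $1\mp S_3(\ell\xi,t)$ converge pointwise to $1-|\xi|/\sqrt{1+\xi^2}$. Their integrals tend to $1$, which is the integral of the limit. Scheffé's lemma gives the convergence in $L^1$. The criterion for $n=1$ is the last formula in (2.9). ∎

## 5 Large time asymptotics: proof of Theorem 1.3, part (b)

Now $c>0$, and $k_0=-\xi/4$ is fixed with $\xi\notin\mathcal V$. We use RH problem 1 with $A=0$ and circles of fixed radius. We write $z=k-k_0$.

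### 5.1 The scalar function

Define

$$d(k)=\exp\Big(\frac1{2\pi i}\int_\Gamma\frac{\log\alpha(s)}{s-k}\,ds\Big),\qquad\nu=-\frac{\log a(k_0)+\log\tilde a(k_0)}{2\pi}, \tag{5.1}$$

where the two logarithms in $\nu$ are continued from infinity along the respective rays. Then $d_+=\alpha d_-$ and $d\to1$ at infinity.

On the lower ray, (2.5) gives $\log\tilde a=(\log a)^*+\log\frac{k+c}{k-c}$, and the argument of $\frac{k+c}{k-c}$ lies in $(0,\pi)$. Letting $k\to k_0$ we find

$$\operatorname{Im}\nu=-\tfrac12\quad\text{if }|k_0|<c,\qquad\operatorname{Im}\nu=0\quad\text{if }|k_0|>c. \tag{5.2}$$

Near $k_0$, subtract from $\log\alpha$ its endpoint value on each ray. The remainder is Lipschitz and vanishes at $k_0$. Hence, for a constant $d_0\ne0$,

$$d(k)=d_0z^{i\nu}\big(1+O(|z\log|z||)\big)\times\begin{cases}1&\text{in quadrants 1 and 4},\\1/a(k_0)&\text{in quadrant 2},\\\tilde a(k_0)&\text{in quadrant 3}.\end{cases} \tag{5.3}$$

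The function $d$ depends on all the solitons and on the radiation. Its modulus on the real line does not, and this is why the profile is universal.

**Lemma 5.1.** *Let $k_1$ be the point of $[-c,c]$ nearest to $k_0$. Then*

$$d(k)d^*(k)=\frac{k-k_1}{k\pm c}\qquad\text{for }\pm\operatorname{Re}z>0 .$$

*Proof.* By (2.5), on both rays $(dd^*)_+=\frac{k-c}{k+c}(dd^*)_-$. So the function equal to $(k\pm c)dd^*$ for $\pm\operatorname{Re}z>0$ is analytic off $k_0$. By (5.3) it is of order $|z|^{-2\operatorname{Im}\nu}$ at $k_0$. By (5.2) it is therefore entire, and it is a monic polynomial of degree one.

If $|k_0|<c$, it vanishes at $k_0$. If $k_0<-c$, it vanishes at $-c$ by its definition. Likewise it vanishes at $c$ if $k_0>c$. ∎

### 5.2 Parametrix and error

Put

$$\eta=\sqrt{2t}\,z,\qquad\kappa=d_0e^{i\theta(k_0)}(2t)^{-i\nu/2},\qquad Y=Z\,\big(e^{i\theta}d/\kappa\big)^{\sigma_3}.$$

The matrix $Y$ has no jump on $\Gamma$ and tends to $\kappa^{-\sigma_3}$. Let $\mathcal D$ be a small closed disc around $k_0$ that contains neither $\pm c$ nor a zero of $a\tilde a$.

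Outside $\mathcal D$, the off-diagonal entries of the jumps contain the factor $e^{-8t|\operatorname{Re}z\operatorname{Im}z|}$, while $|\kappa|^{\pm2}\le Ct^{1/2}$. These jumps are thus exponentially close to $I$ in $L^1\cap L^\infty$.

Inside $\mathcal D$ we use $\Psi_{\rm PC}(\eta)$ with

$$r_1=\frac{b(k_0)}{a(k_0)},\qquad r_2=\frac{b^*(k_0)}{\tilde a(k_0)},\qquad1+r_1r_2=\frac1{a(k_0)\tilde a(k_0)}=e^{2\pi\nu}.$$

If $b(k_0)=0$, then $r_1=r_2=0$, and $\nu=0$ by (5.2). By (2.10) and (5.3), the jumps of $Y$ in $\mathcal D$ are those in (3.4), up to errors $O(|z\log|z||)$ in the coefficients of $\mathsf e^{\pm1}$.

Define $E=\kappa^{\sigma_3}Y$ outside $\mathcal D$, and $E=\kappa^{\sigma_3}Y\Psi_{\rm PC}^{-1}$ inside. Both $Y\eta^{-i\nu\sigma_3}$ and $\Psi_{\rm PC}\eta^{-i\nu\sigma_3}$ are unimodular and bounded near $\eta=0$, so $E$ is bounded. For the same reason, and by (3.5), the matrices

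$$\Psi_{\rm PC}\begin{pmatrix}0&0\\\mathsf e&0\end{pmatrix}\Psi_{\rm PC}^{-1},\qquad\Psi_{\rm PC}\begin{pmatrix}0&1/\mathsf e\\0&0\end{pmatrix}\Psi_{\rm PC}^{-1}$$

are $O(e^{-|\eta|^2})$ on the whole of the rays where they occur. On the cross inside $\mathcal D$ we therefore have

$$|J_E-I|\le C\,|z\log|z||\,e^{-2t|z|^2}.$$

This is $O(t^{-1}\log t)$ in $L^1$, $O(t^{-3/4}\log t)$ in $L^2$, and $o(1)$ in $L^\infty$. On $\partial\mathcal D$ the outer value of $E$ is the inner value times $\Psi_{\rm PC}$. By (3.5), (3.6) and a residue computation,

$$E(k)=I+\frac1{\sqrt{2t}\,(k-k_0)}\begin{pmatrix}0&\gamma_1\\\gamma_2&0\end{pmatrix}+O\Big(\frac{\log t}t\Big),\qquad k=\pm c. \tag{5.4}$$

At these two points

$$Z=\kappa^{-\sigma_3}E\,\kappa^{\sigma_3}\big(e^{i\theta}d\big)^{-\sigma_3},\qquad\theta(\pm c)=\pm cx. \tag{5.5}$$

### 5.3 The spin

Recall that $Z=\Phi^+$ at real $k>k_0$ and $Z=\Phi^-$ at real $k<k_0$. From (5.4) and (5.5),

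$$
\begin{aligned}
\Phi_{22}^+(c)&=e^{icx}d(c)+O(t^{-1}\log t)&&\text{if }k_0<c,\\
\Phi_{22}^-(-c)&=e^{-icx}d(-c)+O(t^{-1}\log t)&&\text{if }k_0>-c.
\end{aligned} \tag{5.6}
$$

In these two cases Lemma 5.1 gives, respectively, $|d(c)|^2=\frac{c-k_1}{2c}$ and $|d(-c)|^2=\frac{c+k_1}{2c}$. By (2.8),

$$S_3=-\frac{k_1}c+O(t^{-1}\log t)$$

for every $\xi\notin\mathcal V$. This is the asserted profile, both inside and outside the cone.

For $|k_0|<c$ both lines of (5.6) apply. The last formula in (2.8) then gives (1.6), with

$$\vartheta(\xi)=\arg\big(b(-c)\,\overline{d(c)}\,d(-c)\big). \tag{5.7}$$

### 5.4 The transported magnetization

By (2.7),

$$e^{2ic(x+h)}=\det\big(\Phi_1^+(-c),\Phi_2^+(c)\big). \tag{5.8}$$

Fix $\xi_1>4c$ with $\xi_1\notin\mathcal V$. On the ray $x=\xi_1t$ both points $\pm c$ lie to the right of $k_0$. Formulas (5.4), (5.5) and (5.8) give $e^{2ich}\to d(c)/d(-c)$. Since $h(\xi_1t,t)$ is real and continuous in $t$, it converges. Therefore

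$$\frac{m(t)}t=\int_0^{\xi_1}\big(1-S_3(\xi t,t)\big)\,d\xi+O(t^{-1})\to2c$$

by dominated convergence. The convergence in $L^1$ follows from this, (2.1) and Scheffé's lemma.

Finally suppose $0\notin\mathcal V$, and take $x=k_0=0$. By (2.7), (5.5) and (5.8),

$$e^{2icm(t)}=-b(-c)\,d(c)\,d(-c)\,\kappa^{-2}\det\big(E_2(-c),E_2(c)\big).$$

By (5.4), the determinant equals $-2\gamma_1c^{-1}(2t)^{-1/2}+O(t^{-1}\log t)$. Here $\gamma_1\neq0$, because $\gamma_1\gamma_2=-\nu/4$ and $\operatorname{Im}\nu=-\frac12$. Also

$$\kappa^{-2}=d_0^{-2}e^{4ic^2t}(2t)^{1/2+i\operatorname{Re}\nu},\qquad\operatorname{Re}\nu=-\frac1\pi\log|a(0)| .$$

Hence $\exp\big(i(2cm(t)-4c^2t-\operatorname{Re}\nu\log t)\big)$ converges as $t\to\infty$. By continuity in $t$ the exponent converges too, which is (1.7). ∎

## Appendix. Proof of Theorem 1.2

**The auxiliary system.** The equations

$$\Phi_x=(-ik\sigma_3+Q)\Phi,\qquad\Phi_t=\big(-2i(k^2-c^2)\sigma_3+2kQ+i\sigma_3(Q_x-Q^2)\big)\Phi$$

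are compatible when the off-diagonal matrix $Q$ satisfies $Q_t=i\sigma_3(Q_{xx}-2Q^3+4c^2Q)$. This is a cubic semilinear Schrödinger system. By the $L^2$-subcritical theory [C], a Schwartz datum has a Schwartz solution that continues as long as $\|Q\|_{L^2}$ stays bounded.

Take as datum the potential (2.4) of $S_0$. The Jost solutions $\Phi^\pm$ evolve by an entire matrix, and $T$ is constant in time. The results of Section 2.2 at $t=0$ use only the $x$-equation. In particular $a(c)=\tilde a(-c)=0$ and $T^\dagger HT=H'$.

**Unitarity.** We claim that $K=(\Phi_1^+(-c),\Phi_2^+(c))$ is unitary for all $t$. For real $k$, the matrices $\widehat\Phi^\pm=((\Phi^\pm)^\dagger)^{-1}$ are the Jost solutions for the potential $-Q^\dagger$. Consider the Hermitian matrix

$$\mathcal B=\widehat\Phi^+H(\Phi^+)^{-1}=\widehat\Phi^-H'(\Phi^-)^{-1}.$$

At $t=0$ it equals $G^\dagger HG$ by (2.6). It therefore extends to an entire function of $k$ for all $t$. In the two half-planes we have

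$$\mathcal B(\Phi_1^-,\Phi_2^+)=(k-c)(\widehat\Phi_1^-,\widehat\Phi_2^+),\qquad\mathcal B(\Phi_1^+,\Phi_2^-)=(k+c)(\widehat\Phi_1^+,\widehat\Phi_2^-).$$

By Liouville's theorem $\mathcal B=kI+\mathcal B_0$, with $\mathcal B_0$ Hermitian. The columns of $K$ are eigenvectors of $\mathcal B_0$ with eigenvalues $c$ and $-c$.

If $c=0$, then $\mathcal B_0=0$ and $\Phi^+$ is unitary. If $c>0$, the columns of $K$ are orthogonal. The coefficient of $k$ in the $x$-equation for $\mathcal B$ gives $Q+Q^\dagger=-i[\sigma_3,\mathcal B_0]$, and this form vanishes on eigenvectors of $\mathcal B_0$. So the lengths of the columns do not depend on $x$, and they equal $1$. The claim is proved.

**Reconstruction of the spin.** Write $K=e^{i\psi}G^{-1}$, where $G\in SU(2)$ is smooth and $\psi-cx\to0$ as $x\to+\infty$. Put $\mathsf S=G\sigma_3G^{-1}$. Then $G\to I$ at $+\infty$. Since $a(c)=\tilde a(-c)=0$, $G$ tends to an off-diagonal constant at $-\infty$. Both limits are approached rapidly, with all derivatives. By (2.7), $S=S_0$ at $t=0$.

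Let $F=G\Phi^+$, $U=F_xF^{-1}$ and $V=F_tF^{-1}$. We have $F_1(-c)=e^{i\psi}e_1$ and $F_2(c)=e^{i\psi}e_2$. Hence each of the matrices

$$X=U,\qquad X=V+2ikL[S]-2ic^2S_3\sigma_3$$

is a traceless polynomial in $k$ of degree at most one, with $X(-c)e_1=ue_1$ and $X(c)e_2=ue_2$ for a common scalar $u$. Every such polynomial has the form $L[v]$. Thus $U$ and $V$ have the form (2.2) for some vector field $j$, which vanishes at $+\infty$.

By (2.3), $S\times j=-S_x$ and $S_t=-j_x+4c^2S_3\,S\times e_3$. The first relation gives $j=S\times S_x+fS$ with a scalar $f$. Then $S\cdot S_t=0$ gives $f_x=0$, so $f=0$ and $S$ solves (1.1).

**Continuation.** The energy $\int(|S_x|^2-4c^2|w|^2)\,dx$ is conserved. The quantity $\mathcal M=\int(1-S_3\tanh x)\,dx$ satisfies $\|w\|_{L^2}^2\le2\mathcal M$ and

$$|\mathcal M'|\le C\|S_x\|_{L^2}\le C(1+\mathcal M)^{1/2}.$$

So $\|Q\|_{L^2}\le C(\|S_x\|_{L^2}+\|w\|_{L^2})$ is bounded on finite time intervals, and the solution is global. ∎
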